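\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\p}{\partial}
\newcommand{\op}{\overline\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\bb}{\mathfrak b}
\newcommand{\X}{\mathcal X}
\newcommand{\V}{\mathcal V}
\newcommand{\Sol}{\mathcal S}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[The Calder\'on problem on surfaces with partial data]{The Calder\'on problem on Riemannian surfaces with partial data and rough coefficients}
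\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Cauchy data of a Laplace type operator, measured on an arbitrary open subset of the boundary of a compact surface, determine the surface, its conformal structure, the vector bundle on which the operator acts and the operator itself, up to the natural gauge. The surface need not be orientable, the metric is only bounded and measurable, first order terms are allowed, and the potential lies in the endpoint class $L\log L$, which contains $L^p$ for every $p>1$. In the presence of a potential, an unknown surface had been recovered only from full data in the smooth scalar case. For general potentials, the range $p>1$ had been reached only for full data on planar domains.

The proof is local. It rests on estimates that are uniform over all harmonic weights which are bounded on an annulus with a gap. They imply that the map taking solutions of one equation to solutions of the other is a local operator of order zero.
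\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
C\^arstea, Liimatainen and Tzou \cite[Theorem 1.1]{CLT} proved that the Dirichlet-to-Neumann map (DN map) of $\Delta_g+q$, known on the whole boundary, determines a smooth Riemannian surface and a smooth potential up to a conformal gauge. They left aside partial data and first order terms, and expected their proof to admit extensions. In this paper we treat both at once, for systems of any rank and for potentials at the endpoint of integrability. The argument is different from theirs and does not rely on any earlier uniqueness theorem.

\subsection{The Calder\'on problem with partial data}
Let $M$ be a compact connected smooth surface, not necessarily orientable. Let $g$ be a metric which is measurable, bounded and uniformly positive in smooth charts, and let $E\to M$ be a smooth real or complex vector bundle of rank $m$. A \emph{Laplace type operator} $P$ is given by a bilinear form $\bb$ on $H^1(M;E)\times H^1(M;E^*)$ which in charts and local trivializations reads
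\begin{equation}\label{eq:form}
\bb(u,v)=\int\big(g^{ij}(\p_iu+B_iu)\cdot\p_jv+g^{ij}(A_i\p_ju)\cdot v+Qu\cdot v\big)\,dV_g .
\end{equation}
Thus $Pu=-\operatorname{div}(\nabla u+Bu)+A\cdot\nabla u+Qu$. The coefficients are matrices, and we assume throughout that
\begin{equation}\label{eq:class}
A,B\in L^2\log^2L,\qquad Q\in L\log L .
\end{equation}
Here $f\in L^p\log^sL$ means $\int|f|^p\log^s(e+|f|)<\infty$. In particular we allow $A,B\in L^p$ for any $p>2$ and $Q\in L^p$ for any $p>1$. No symmetry or positivity is assumed.

For an open set $\Gamma\subset\p M$, let $H^1_\Gamma$ consist of the $H^1$ sections whose trace has compact support in $\Gamma$. If $u\in H^1_\Gamma$ solves $Pu=0$ in the interior, then for $v\in H^1_\Gamma$ the number $\bb(u,v)$ depends only on $v|_\Gamma$. This functional of $v|_\Gamma$ is the Neumann datum $Nu$. The \emph{partial Cauchy data set} is
\[
\mathcal C_\Gamma(P)=\{(u|_\Gamma,Nu):\ u\in H^1_\Gamma(M;E),\ Pu=0\}.
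\]
If $0$ is not a Dirichlet eigenvalue, it is the graph of the local DN map.

Now let $P_1,P_2$ be two such operators, on $(M_1,g_1,E_1)$ and $(M_2,g_2,E_2)$. A \emph{gauge transformation} is a pair $(J,a)$ of the following kind. The map $J:M_1\to M_2$ is a quasiconformal homeomorphism with $g_1=\lambda J^*g_2$ a.e.\ for a positive function $\lambda$. The map $a:E_1\to J^*E_2$ is a continuous bundle isomorphism with $da\in L^2\log^2L$ in local trivializations. The pair acts on $H^1$ sections of $E_1$ and $E_1^*$ by
\[
u_*=(au)\circ J^{-1},\qquad v_*=(a^{-t}v)\circ J^{-1}.
\]
We say that $\Gamma$ is a \emph{mutual boundary part} if we have fixed a diffeomorphism between nonempty open subsets of $\p M_1$ and $\p M_2$, both called $\Gamma$, and a smooth identification of the bundles over $\Gamma$.

\begin{theorem}[Uniqueness with partial data]\label{thm:main}
Let $P_1,P_2$ be Laplace type operators satisfying \eqref{eq:class}, with a mutual boundary part $\Gamma$. Then $\mathcal C_\Gamma(P_1)=\mathcal C_\Gamma(P_2)$ if and only if there is a gauge transformation $(J,a)$ with $J|_\Gamma=\Id$, $a|_\Gamma=\Id$ and
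\begin{equation}\label{eq:intertwine}
\bb_2(u_*,v_*)=\bb_1(u,v)
\end{equation}
for all $u,v\in H^1_\Gamma$. In that case, in local trivializations,
\begin{equation}\label{eq:da}
2\,da=J^*(A_2-B_2)\,a-a\,(A_1-B_1).
\end{equation}
\end{theorem}

Nothing is assumed about the topology of the surfaces, the bundles or the inaccessible parts of the boundaries. The first special case contains \cite[Theorem 1.1]{CLT}.

\begin{corollary}[Schr\"odinger operators]\label{cor:schr}
Let $q_j\in L\log L(M_j)$ be complex valued, and assume that $\mathcal C_\Gamma(\Delta_{g_1}+q_1)=\mathcal C_\Gamma(\Delta_{g_2}+q_2)$. Then there is a quasiconformal homeomorphism $J:M_1\to M_2$ with $J|_\Gamma=\Id$ and
\[
g_1=\lambda J^*g_2,\qquad q_1=\lambda^{-1}J^*q_2 .
\]
If the metrics are smooth, $J$ is a smooth diffeomorphism. If the potentials are also smooth, and the DN maps $f\mapsto\p_\nu u_f|_\Gamma$ are defined and agree on $C_c^\infty(\Gamma)$, then the hypothesis holds and $\lambda|_\Gamma=1$.
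\end{corollary}

\begin{corollary}[Connections]\label{cor:conn}
Let $P_j$ have the form $\int(\langle\nabla^ju,\nabla^jv\rangle_{g_j}+Q_ju\cdot v)\,dV_{g_j}$, where $\nabla^j$ denotes a connection on $E_j$ with coefficients in $L^2\log^2L$ as well as its dual, and $Q_j\in L\log L$. If $\mathcal C_\Gamma(P_1)=\mathcal C_\Gamma(P_2)$, then $a$ carries $\nabla^1$ to $J^*\nabla^2$, and $Q_1=\lambda^{-1}a^{-1}(J^*Q_2)a$.
\end{corollary}

Corollary \ref{cor:conn} applies, for example, to the Jacobi operator of a minimal surface of any codimension. We deduce Theorem \ref{thm:main} from a result on interior measurements, which also covers closed surfaces.

\begin{theorem}[Uniqueness with interior data]\label{thm:interior}
Let $P_1,P_2$ be as above, where $\p M_j$ may be empty. Assume that the interiors contain a common nonempty open set $W$ on which the metrics, bundles and operators agree, and that $P_j:H^1_0\to H^{-1}$ has an inverse $G_j$. If $G_1f=G_2f$ on $W$ for all $f\in H^{-1}$ with compact support in $W$, then there is a gauge transformation, equal to the identity on $W$, which satisfies \eqref{eq:intertwine} on $H^1_0$ and \eqref{eq:da}.
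\end{theorem}

The class $L\log L$ is the endpoint of the scale $L\log^sL$. Indeed, for $0\le s<1$ and $1+s<\beta<2$ the potential $q=|x|^{-2}|\log|x||^{-\beta}$ is in $L\log^sL$ near $0$, but $\int qu^2=\infty$ for the $H^1$ function $u=|\log|x||^{(\beta-1)/2}$. The form \eqref{eq:form} is then undefined. Also, uniqueness can fail if the Dirichlet and Neumann data are taken on disjoint sets \cite{DKN}. We do not claim that the class for $A$ and $B$ is optimal. Our results do not cover a scalar conductivity which is merely bounded, as in \cite{AP}.

\subsubsection{Earlier results}
For full data in the plane, Nachman \cite{Na} treated potentials of conductivity type and Bukhgeim \cite{Bu} general regular potentials. The range $q\in L^p$, $p>4/3$, was reached by Bl\aa sten--Tzou--Wang \cite{BTW}, and on known surfaces by Ma \cite{Ma}. Recently Feizmohammadi \cite{Fe} and C\^arstea--Wang \cite{CW} obtained all $p>1$, for planar domains and full data. Bounded measurable conductivities in the plane were treated by Astala--P\"aiv\"arinta \cite{AP} and Astala--Lassas--P\"aiv\"arinta \cite{ALP}.

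With partial data, regular potentials were recovered by Imanuvilov--Uhlmann--Yamamoto \cite{IUY1} on planar domains and by Guillarmou--Tzou \cite{GT1} on known Riemann surfaces. See \cite{IY1} for $W^{1,p}$ potentials, $p>2$. General scalar operators and systems on planar domains were studied in \cite{IUY2,IY2}. On a known surface, connections were recovered from full data in \cite{GT2,AGTU}, and from partial data on line bundles by Tzou \cite{Tz}.

An unknown surface was recovered by Lassas--Uhlmann \cite{LU} when $q=0$, and in \cite{CLT} when $q$ is smooth and the data are full. In dimensions $n\ge3$, the preprints \cite{OA1,OA2} recover smooth metrics and certain unitary connections from one boundary patch, and \cite{CLLT} recovers an analytic metric and potential. These works do not treat dimension two.

To our knowledge, Corollary \ref{cor:schr} is new already for smooth coefficients when $\Gamma\ne\p M$ and the surface is unknown. It also appears to be new on the Euclidean disc, both for partial data with $q\in L^p$ and for full data with general $q\in L\log L$.

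\subsubsection{Sketch of the proof of Theorem \ref{thm:interior}}
Suppose that the operators have been identified on an open set $\Omega\supset W$, and let $x_0\in\p\Omega$. Let $T$ send the solution of $P_1u=f$, with $f$ supported in $\Omega$, to the solution for $P_2$ with the same source. We surround $x_0$ by an annulus with a gap lying in $\Omega$, and use harmonic weights $\varphi$ which are bounded on this annulus. Such weights can be cut off at no cost, yet they are almost arbitrary near $x_0$. We show that $T$ preserves bounds of the form $|\p u|\le Ce^\varphi$, with constants independent of $\varphi$. By linearity in $\varphi$ and the Hahn--Banach theorem, the conformal identification then extends past $x_0$.

Next we move $\varphi$ from $0$ to infinity and sum the increments. This shows that $T$ is a local operator of finite order. Complex geometric optics solutions (CGOs) show that the order is zero, so that $T$ is a gauge transformation near $x_0$.

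Several ideas come from earlier work. Detecting the conformal structure by comparing a CGO on one surface with a weighted estimate on the other is the idea of \cite{CLT}. Passing to a first order system for $\p u$ follows Brown--Uhlmann \cite{BU}. The functional $k$ in Lemma \ref{lem:local} is a mixed Green kernel. Such a kernel, and the transfer of solutions through its flux, are central in \cite{OA1}, where they are constructed and estimated by other means. The global step adapts the Poisson embedding of Lassas--Liimatainen--Salo \cite{LLS}, with an exterior cap and a touching disc as in \cite{OA1}, and with quotients of solutions as coordinates as in \cite{CLLT}.

\subsubsection{Organization of the paper}
Section \ref{sec:local} contains the local theory and Section \ref{sec:weights} the weighted estimates. In Section \ref{sec:cont} we continue the identification past one point. The theorems and corollaries are proved in Section \ref{sec:global}. Three routine arguments are placed in the Appendix.

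\section{Local theory}\label{sec:local}
Until the end of the proof of Theorem \ref{thm:interior} the bundles are real. We write $D(y,r)$ for an open disc in $\C$, $D_r=D(0,r)$, and $\op^{-1}$ for convolution with $1/(\pi z)$.

\subsection{Function spaces and conformal charts}
The Lorentz norm $\norm f_{2,1}=\int_0^\infty t^{-1/2}f^*(t)\,dt$ is invariant under $f\mapsto rf(r\,\cdot)$. We use the following standard facts on a disc or half disc, see \cite{BS,St,Tr}.
\begin{itemize}
\item[(F1)] We have $L^2\log^2L\subset L^{2,1}$, $(L^2\log^2L)\cdot L^2\subset L\log L$ and $L^{2,1}\cdot L^{2,\infty}\subset L^1$. By Trudinger's inequality,
\[
\norm{Au}_2\le C\norm A_{L^2\log^2L}\norm u_{H^1},\qquad \norm{Quv}_1\le C\norm Q_{L\log L}\norm u_{H^1}\norm v_{H^1}.
\]
The norms of $L^2\log^2L$, $L\log L$ and $L^{2,1}$ are absolutely continuous.
\item[(F2)] Convolution with $|z|^{-1}$ maps $L^{2,1}\to C^0$, $L^1\to L^{2,\infty}$ and $L\log L\to L^{2,1}$. Calder\'on--Zygmund operators are bounded on $L^{2,1}$. A function with gradient in $L^{2,1}$ is continuous up to the boundary.
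\end{itemize}
Let $\X$ be the algebra of functions with gradient in $L^{2,1}_{\rm loc}$.

By the measurable Riemann mapping theorem \cite{AIM}, $M$ has quasiconformal charts in which $g$ is a multiple of the Euclidean metric. We call them \emph{conformal charts}. Their transition maps are holomorphic or antiholomorphic. At the boundary, reflecting $g$ gives conformal half disc charts. Quasiconformal maps preserve $H^1$, and they preserve \eqref{eq:class} by Appendix \ref{app:qc}. So in a conformal chart $\bb$ has the form \eqref{eq:form} with the Euclidean metric. The classes $\X$, $C^1$ and $L^{2,1}$ always refer to conformal charts. The transpose $P^t$ is again a Laplace type operator.

\subsection{The similarity principle and a normal form}
In what follows $\eps_0>0$ is a small constant depending only on $m$. The next lemma is the classical similarity principle of Carleman, Bers and Vekua.

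\begin{lemma}\label{lem:sim}
Let $w\in\X$ be vector valued on a connected open set, with $|\op w|\le\beta|w|$ and $\beta\in L^{2,1}$.
\begin{enumerate}
\item[(a)] Either $w\equiv0$, or at each point $y$ we have $w=(z-y)^k(c+o(1))$ for some integer $k\ge0$ and $c\ne0$.
\item[(b)] Let $w_t$, $t\to\infty$, be such functions near $y$ with the same $\beta$, and suppose that the functions $\zeta\mapsto w_t(y+\zeta/t)$ are locally uniformly bounded. Then a subsequence converges locally uniformly to an entire function $f$. If $w_t=(z-y)^k(c_t+o(1))$ as $z\to y$, then $t^{-k}c_t\to f^{(k)}(0)/k!$ along this subsequence.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\op w=\mu w$ with a matrix $|\mu|\le\beta$. On a disc where $\norm\beta_{2,1}$ is small, the equation $\Theta=I+\op^{-1}(\mu\Theta)$ has a solution $\Theta\in\X$ with $|\Theta-I|\le C\norm\beta_{2,1}$, by (F2). Then $\Theta^{-1}w$ is holomorphic, which gives (a). For (b), use the discs $D(y,R/t)$, on which $\Theta\to I$ uniformly, and Montel's theorem.
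\end{proof}

A \emph{frame} is an invertible matrix valued solution of $PU=0$. The following lemma is proved in Appendix \ref{app:normal}.

\begin{lemma}\label{lem:normal}
In an interior conformal chart the following hold.
\begin{enumerate}
\item[(a)] If $u\in H^1_{\rm loc}$ and $Pu\in L^{2,1}_{\rm loc}$, then $u\in\X$. Frames exist near every point.
\item[(b)] If $U$ is a frame and $u,v\in\X$, with $v$ compactly supported, then
\begin{equation}\label{eq:normal}
\bb(Uu,U^{-t}v)=\int\nabla u\cdot\nabla v+(Z\cdot\nabla u)\cdot v,\qquad Z=U^{-1}\big((A-B)U-2\nabla U\big).
\end{equation}
Hence $P(Uu)=-4ULu$, where
\[
Lu=\op\p u-\Re(\alpha\,\p u),\qquad \alpha=\tfrac12(Z_1+iZ_2)\in L^{2,1}_{\rm loc}.
\]
\item[(c)] If $u\in\X$ and $Lu\in L^{2,1}_{\rm loc}$, then $\p u\in\X$. Locally $\norm u_{C^1}\le C(\norm{Uu}_{H^1}+\norm{Lu}_{2,1})$.
\end{enumerate}
\end{lemma}

Applying Lemma \ref{lem:sim} to $w=\p u$ gives \emph{unique continuation}: a solution of $Pu=0$ on a connected open set which vanishes on an open subset vanishes identically.

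\subsection{Local weighted estimates and Runge approximation}
By shrinking a chart and rescaling it we can make $\norm\alpha_{2,1}$ as small as we wish.

\begin{lemma}\label{lem:weighted}
Assume that $\norm\alpha_{L^{2,1}(D_7)}\le\eps_0$, and let $\varphi$ be a real harmonic polynomial. The following hold with $C$ independent of $\varphi$.
\begin{enumerate}
\item[(a)] If $w\in\X$ has compact support in $D_7$, then
\[
\sup e^{-\varphi}|w|\le C\norm{e^{-\varphi}(\op w-\Re(\alpha w))}_{2,1}.
\]
\item[(b)] Given $F\in L^{2,1}(D_7;\R^m)$, $y\in D_7$ and $\xi\in\C^m$, there is a real $u$, depending linearly on $(F,\xi)$, with $Lu=F$, $\p u(y)=\xi$ and
\[
\sup_{D_7}e^{-\varphi}|\p u|\le C\big(\norm{e^{-\varphi}F}_{2,1}+e^{-\varphi(y)}|\xi|\big).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\varphi=\Re\Phi$ with $\Phi$ holomorphic. For (a), use $e^{-\Phi}w=\op^{-1}(e^{-\Phi}\op w)$ and (F2), and absorb the term containing $\alpha$. For (b), solve
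\[
w=e^{\Phi}\big(e^{-\Phi(y)}\xi+\op^{-1}h-(\op^{-1}h)(y)\big),\qquad h=1_{D_7}e^{-\Phi}(\Re(\alpha w)+F),
\]
by contraction in the norm $\sup e^{-\varphi}|w|$. Then $\op w=\Re(\alpha w)+F$ is real. Thus $\Re(w\,dz)$ is closed, and $w=\p u$ for a real $u$.
\end{proof}

Assume now that $P:H^1_0\to H^{-1}$ has an inverse $G$. Fix a closed disc $W_0$ in an interior conformal chart, and write $u^f=Gf$ for $f\in L^{2,1}$ supported in $W_0$.

\begin{lemma}\label{lem:runge}
For distinct interior points $x,x'$, the pair $(u^f(x),u^f(x'))$ takes all values in $E_x\oplus E_{x'}$. If $x\notin W_0$ and $U$ is a frame near $x$, then $\p(U^{-1}u^f)(x)$ takes all values in $\C^m$.
\end{lemma}
\begin{proof}
Let $\Delta$ be the union of small closed discs about $x$ and $x'$, and use only sources supported in a disc $W'\subset W_0\setminus\Delta$. A functional on $H^1(\Delta)$ that annihilates these $u^f$ defines $h\in H^{-1}$ supported in $\Delta$. Then $v=G^th$ vanishes on $W'$, and so outside $\Delta$ by unique continuation. For any solution $u$ near $\Delta$ we get $\langle h,u\rangle=\bb(u,v)=0$. Hence such $u$ are $H^1(\Delta)$ limits of functions $u^f$, and in a frame the convergence is $C^1$ near $x$ and $x'$. Local solutions have arbitrary values and gradients by Lemma \ref{lem:weighted}(b). Finally, a dense subspace of a finite dimensional space is the whole space.
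\end{proof}

\section{Weighted estimates and CGO solutions}\label{sec:weights}
We keep $G$ and $W_0$ as above. Fix an interior conformal chart containing $\overline D_{10}$ and disjoint from $W_0$, and a frame $U$ on it with $\norm\alpha_{L^{2,1}(D_{10})}\le\eps_0$. On $D_{10}$ we write $u$ for $U^{-1}u$ and identify $Pu$ with $Lu$. Let
\[
\V=\{GF:\ F\in L^{2,1}\text{ has compact support in the interior}\}.
\]
For a smooth function $\chi$, the commutator $[L,\chi]u$ is supported in $\supp\nabla\chi$ and is bounded by $C_\chi(1+|\alpha|)(|u|+|\p u|)$. So by Lemma \ref{lem:normal}, $\V$ is stable under multiplication by $C_c^\infty(D_{10})$, and
\begin{equation}\label{eq:G}
\norm{GF}_{C^1(D_9)}\le C\norm F_{2,1}\quad\text{if }\supp F\subset D_9\cup W_0.
\end{equation}

\subsection{The weights}
We split an annulus into two closed sets,
\[
K=\{2\le|z|\le7,\ |\arg z|\le\tfrac\pi{12}\},\qquad O=\{2\le|z|\le7,\ |\arg z|\ge\tfrac\pi{12}\}.
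\]
Let $K_t$ be the closed $t$-neighborhood of $K$, and set
\[
O_1=O\cap\{3\le|z|\le4\},\qquad O_2=O\cap\{5\le|z|\le6\}.
\]
Fix $\chi_1\in C_c^\infty(D_4)$ equal to $1$ on $D_3$, and $\chi_2\in C_c^\infty(D_6)$ equal to $1$ on $D_5$.

A \emph{weight} is a real harmonic polynomial $\varphi$ with $|\varphi|\le1$ on $O$. The weights form a convex set. It is essential that \emph{the constants in this section do not depend on the weight}. We put
\[
\norm u_\varphi=\sup_{D_7\setminus K}e^{-\varphi}|\p u|+\norm u_{C^1(D_8\setminus(D_2\cup K))}.
\]
Weights are supplied by the following case of the Bernstein--Walsh theorem.

\begin{lemma}\label{lem:poly}
Let $\Lambda_0,\Lambda_1\subset D_8$ be disjoint compact sets with $\C\setminus(\Lambda_0\cup\Lambda_1)$ connected. There are constants $C,\kappa$ and holomorphic polynomials $p_s$, $s\ge1$, with
\[
|p_s|\le1/s\ \text{ on }\Lambda_0,\qquad|p_s-1|\le1/s\ \text{ on }\Lambda_1,\qquad|p_s|\le Cs^\kappa\ \text{ on }D_8.
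\]
\end{lemma}
\begin{proof}
Runge's theorem gives a polynomial $p$ with $|p|\le\frac1{10}$ on $\Lambda_0$ and $|p-1|\le\frac1{10}$ on $\Lambda_1$. Let $e_k(t)=\sum_{i>k}\binom{2k+1}it^i(1-t)^{2k+1-i}$. Then $e_k(t)+e_k(1-t)=1$, $|e_k(t)|\le2^{-k}$ for $|t|\le\frac1{10}$, and $|e_k(t)|\le(1+2|t|)^{2k+1}$. Take $p_s=e_k\circ p$ with $k=\lceil\log_2s\rceil$.
\end{proof}

We record two consequences. With $(\Lambda_0,\Lambda_1)=(O_1,O_2)$, the harmonic polynomial $\psi=\tau\Re p_\tau$ satisfies
\begin{equation}\label{eq:psi}
|\psi|\le1\ \text{ on }O_1,\qquad|\psi-\tau|\le1\ \text{ on }O_2.
\end{equation}
Next take $(\Lambda_0,\Lambda_1)=(O,\overline D_1)$. For a complex affine function $l$ and $s=1+\sup_{D_7}|l|$, the function $\varphi[l]=\Re(l\,p_s)$ is a weight with
\begin{equation}\label{eq:affine}
|\varphi[l]-\Re l|\le1\ \text{ on }\overline D_1,\qquad|\varphi[l]|\le Cs^{\kappa+1}\ \text{ on }D_7.
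\end{equation}

\subsection{A Carleman type estimate}
Let $Y=K_{3/10}\setminus K_{1/10}$.

\begin{proposition}\label{prop:apriori}
Let $\varphi$ be a weight, and let $u\in\V$ satisfy $\supp Pu\subset K_{1/10}\cup W_0$. Then $|\p u|\le Ce^\varphi d$ on $\overline D_1$, where
\[
d=\sup_{Y\cap D_6}e^{-\varphi}|\p u|+\norm u_{C^1(Y\setminus D_3)}+\norm{Pu}_{L^{2,1}(W_0)}.
\]
\end{proposition}
\begin{proof}
Let $\eta$ be smooth, equal to $0$ near $K_{1/10}$ and to $1$ outside $K_{1/5}$. Put $m_i=\norm u_{C^1(O_i\setminus K_{1/10})}$ for $i=1,2$. Take $\psi$ as in \eqref{eq:psi}. Below, $C$ is independent of $\tau$.

The function $w=\chi_2\eta\,\p u$ satisfies $\op w-\Re(\alpha w)=(\eta\,\op\chi_2+\chi_2\,\op\eta)\p u$. The two terms are supported in $O_2\setminus K_{1/10}$ and $Y\cap D_6$ respectively. Lemma \ref{lem:weighted}(a), applied with $\varphi+\psi$, gives
\begin{equation}\label{eq:inner}
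\sup e^{-\varphi-\psi}|w|\le Ce^{-\tau}m_2+C_\tau d.
\end{equation}
On $O_1\setminus K_{3/10}$ we have $w=\p u$ and $|\varphi+\psi|\le2$. On $O_1\cap Y$ both $u$ and $\p u$ are controlled by $d$. Integrating $du$ along circular arcs starting in $Y$, we get
\[
m_1\le Ce^{-\tau}m_2+C_\tau d.
\]

Next, $(1-\chi_1)\eta u\in\V$, and its source is $1_{W_0}Pu+[L,(1-\chi_1)\eta]u$. The commutator is supported in $(O_1\setminus K_{1/10})\cup(Y\setminus D_3)$. So \eqref{eq:G} gives $m_2\le C(m_1+d)$. Fixing $\tau$ large, we conclude that $m_2\le Cd$. The claim follows from \eqref{eq:inner}.
\end{proof}

\subsection{Construction of the CGOs}
By a \emph{source} we mean in Sections \ref{sec:weights} and \ref{sec:cont} a function $F\in L^{2,1}(\C;\R^m)$ that vanishes outside $D_4\setminus K$, whenever it is the datum of the following proposition.

\begin{proposition}\label{prop:cgo}
Let $\varphi$ be a weight and $y\in\overline D_1$. For each source $F$ and $\xi\in\C^m$ there is $u=S_\varphi(F,\xi)\in\V$, linear in $(F,\xi)$, such that
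\[
\supp(Pu-F)\subset K,\qquad\p u(y)=\xi,\qquad\norm u_\varphi\le C\big(\norm{e^{-\varphi}F}_{2,1}+e^{-\varphi(y)}|\xi|\big).
\]
\end{proposition}
\begin{proof}
Let $u_0$ be given by Lemma \ref{lem:weighted}(b) with $\varphi-\psi$ in place of $\varphi$, normalized by $u_0(-5)=0$. Put $I=\norm{e^{\psi-\varphi}F}_{2,1}+e^{(\psi-\varphi)(y)}|\xi|$. Integrating $du_0$ along paths in $O_2$ and in $O$ gives
\[
\norm{u_0}_{C^1(O_2)}\le Ce^{-\tau}I,\qquad\norm{u_0}_{C^1(O)}\le C_\tau I.
\]
Define
\[
F_0=1_{O_2}[L,\chi_2]u_0,\qquad S'(F,\xi)=\chi_2u_0-(1-\chi_1)GF_0,\qquad R(F,\xi)=1_{O_1}[L,\chi_1]GF_0.
\]
Then $S'(F,\xi)\in\V$, and $PS'(F,\xi)=F+R(F,\xi)$ outside $K$. Also $\p S'(F,\xi)(y)=\xi$. By \eqref{eq:G} and the bound $|\varphi|\le1$ on $O$,
\[
\norm{S'(F,\xi)}_\varphi\le C_\tau I,\qquad\norm{R(F,\xi)}_{2,1}\le Ce^{-\tau}I,
\]
with $C$ independent of $\tau$. If $F$ is supported in $O_1$ and $\xi=0$, then $I\le e^2\norm F_{2,1}$. Fix $\tau$ so that $R_0=R(\cdot,0)$ has norm at most $\frac12$ on $L^{2,1}(O_1)$. Then
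\[
S_\varphi(F,\xi)=S'(F,\xi)-S'\big((1+R_0)^{-1}R(F,\xi),0\big)
\]
has the required properties.
\end{proof}

\section{Continuation past a boundary point of the known set}\label{sec:cont}
We now consider two operators $P_1,P_2$ with a common disc $W_0$. Each has a chart and a frame $U_j$ as in Section \ref{sec:weights}. Let
\[
\Sigma=\{0<|z|<9,\ |\arg z|<\pi/3\},\qquad\Sol=\{u\in\V_1:\ \supp P_1u\subset K\cup W_0\}.
\]
Note that $K_{1/2}\subset\Sigma$. We make three assumptions, which are verified in Section \ref{sec:global}.
\begin{itemize}
\item[(H1)] $J:\Sigma\to D_{10}$ is holomorphic, $|J'-1|\le\frac1{100}$, and $J(z)\to0$ as $z\to0$.
\item[(H2)] $T:\Sol\to\V_2$ is linear, $\supp P_2Tu\subset J(K)\cup W_0$, $P_2Tu=P_1u$ on $W_0$, and $(Tu)\circ J=u$ on $\Sigma$ in the given frames.
\item[(H3)] The columns of $U_1$ are restrictions of elements of $\Sol$, which $T$ maps to the columns of $U_2$.
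\end{itemize}
Since $\Sigma$ is convex, $J$ is injective and $|J(z)-z|\le|z|/100$. The goal of this section is to prove two propositions.

\begin{proposition}\label{prop:conf}
The map $J$ extends holomorphically to a neighborhood of $0$.
\end{proposition}

\begin{proposition}\label{prop:coeff}
If $J=\Id$, then on $D_{1/2}$ we have $\alpha_1=\alpha_2$ and $Tu=u$ for all $u\in\Sol$.
\end{proposition}

Both rest on the next estimate.

\begin{lemma}\label{lem:transfer}
Let $\varphi_1,\varphi_2$ be weights with $|\varphi_1-\varphi_2\circ J|\le1$ on $K_{1/2}$. Then for $u\in\Sol$ and $y\in\overline D_1$,
\[
|\p(Tu)(y)|\le Ce^{\varphi_2(y)}\big(\norm u_{\varphi_1}+\norm{P_1u}_{L^{2,1}(W_0)}\big),
\]
with $C$ independent of the weights.
\end{lemma}
\begin{proof}
We have $J(K)\subset K_{1/10}$, so Proposition \ref{prop:apriori} applies to $Tu$ and $\varphi_2$. By Rouch\'e's theorem, each $z'\in Y$ equals $J(z)$ for some $z$ with $|z-z'|<\frac1{10}$. Then $z\in K_{1/2}\setminus K$. If $z'\in D_6$ then $z\in D_7$, and if $z'\notin D_3$ then $z\in D_8\setminus D_2$. Since $(Tu)\circ J=u$ near $z$, the quantity $d$ for $Tu$ is bounded by a constant times the expression in parentheses.
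\end{proof}

\subsection{The conformal structure}
\begin{proof}[Proof of Proposition \ref{prop:conf}]
Let $x=\frac12$, and let $\varphi_1,\varphi_2$ be as in Lemma \ref{lem:transfer}. For a unit vector $\xi$, Proposition \ref{prop:cgo} gives $u\in\Sol$ with $\p u(x)=\xi$, $P_1u=0$ on $W_0$ and $\norm u_{\varphi_1}\le Ce^{-\varphi_1(x)}$. Thus
\[
\tfrac12\le|\p(Tu)(J(x))|\le Ce^{\varphi_2(J(x))-\varphi_1(x)}.
\]
The same holds for $(-\varphi_1,-\varphi_2)$, so $|\varphi_1(x)-\varphi_2(J(x))|\le C$. By homogeneity, \emph{all} real harmonic polynomials satisfy
\[
|\varphi_1(x)-\varphi_2(J(x))|\le C\Big(\sup_O|\varphi_1|+\sup_O|\varphi_2|+\sup_{K_{1/2}}|\varphi_1-\varphi_2\circ J|\Big).
\]
The Hahn--Banach theorem gives real measures $\mu_1,\mu_2$ on $O$ and $\nu$ on $K_{1/2}$ with
\[
\varphi_1(x)-\varphi_2(J(x))=\int\varphi_1\,d\mu_1-\int\varphi_2\,d\mu_2+\int(\varphi_1-\varphi_2\circ J)\,d\nu.
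\]
Hence the measures $\sigma_1=\delta_x-\mu_1-\nu$ and $\sigma_2=\delta_{J(x)}-\mu_2-J_*\nu$ annihilate harmonic polynomials. They are supported in $D_8$, so their potentials $h_j=\log|\cdot|*\sigma_j$ vanish for $|z|>8$.

Let $\Sigma'=\{z\in\Sigma:|\arg z|<\pi/24\}$. Neither $\Sigma'$ nor $J(\Sigma')$ meets $O$. By conformal invariance, $h_1$ and $h_2\circ J$ both have Laplacian $2\pi(\delta_x-\nu)$ in $\Sigma'$. Both vanish on the part of $\Sigma'$ where $|z|>17/2$. Therefore $h_1=h_2\circ J$ in $\Sigma'$.

Each $h_j$ is harmonic in $D_1$ apart from one logarithmic pole near $\frac12$. So it is harmonic and nonconstant near $0$. Write $h_j-h_j(0)=\Re(\zeta_j^{k_j})$, where $k_j\ge1$ and $\zeta_j$ is a holomorphic coordinate vanishing at $0$. Then $\zeta_1^{k_1}=(\zeta_2\circ J)^{k_2}$ on $\Sigma'$ near $0$. As $|J(z)|$ is comparable to $|z|$, we have $k_1=k_2$. So $\zeta_2\circ J=c\,\zeta_1$ there, for a root of unity $c$. The map $\zeta_2^{-1}(c\,\zeta_1)$ is the desired extension, and its derivative at $0$ is nonzero.
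\end{proof}

\subsection{Locality of the transfer map}
For the rest of this section $J=\Id$. Fix $y\in D_{1/2}$ and put $\ell(u)=\p(Tu)(y)$. By Lemma \ref{lem:transfer}, for every weight $\varphi$,
\begin{equation}\label{eq:ell}
|\ell(u)|\le Ce^{\varphi(y)}\big(\norm u_\varphi+\norm{P_1u}_{L^{2,1}(W_0)}\big),\qquad u\in\Sol.
\end{equation}

\begin{lemma}\label{lem:local}
There are $C,N$ such that $|\ell(u)|\le Cr^{-N}\sup_{D(y,2r)}|\p u|$ for all $u\in\Sol$ and $0<r<\frac14$.
\end{lemma}
\begin{proof}
Write $G=G_1$, $L=L_1$ and $S_\varphi F=S_\varphi(F,0)$. For a source $F$ we have $GF-S_\varphi F\in\Sol$, and we define
\[
k_\varphi(F)=\ell(GF-S_\varphi F).
\]

\emph{Step 1: changing the weight.} If $|\varphi-\varphi'|\le1$ on $D_7$, then \eqref{eq:ell} and Proposition \ref{prop:cgo} give
\[
|k_\varphi(F)-k_{\varphi'}(F)|=|\ell(S_{\varphi'}F-S_\varphi F)|\le C\norm{e^{\varphi(y)-\varphi}F}_{2,1}.
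\]
Now let $\varphi,\varphi'$ be any weights such that $\varphi(y)-\varphi\le-s$ and $\varphi'(y)-\varphi'\le-s$ on $\supp F$. The same inequality holds for all weights on the segment between them. Dividing this segment into short steps, we obtain
\begin{equation}\label{eq:path}
|k_\varphi(F)-k_{\varphi'}(F)|\le C\Big(1+\sup_{D_7}|\varphi-\varphi'|\Big)e^{-s}\norm F_{2,1}.
\end{equation}

\emph{Step 2: the limit.} We call a sequence of weights $\varphi_n$ \emph{adapted} to a compact set $\Lambda$ if, for some constants $C'$ and $\kappa'$,
\[
\varphi_n(y)\le C'-n,\qquad\varphi_n\ge-C'\ \text{ on }\Lambda,\qquad\sup_{D_7}|\varphi_n|\le C'n^{\kappa'}.
\]
Every $x\in\overline D_4\setminus\{y\}$ is the center of a closed disc $\Delta$ such that $O\cup\Delta$ has an adapted sequence. Indeed, join $y$ to infinity by a path avoiding $O$ and $x$, and take $\Delta$ small and disjoint from the path. Apply Lemma \ref{lem:poly} with $\Lambda_1=\{y\}$, and with $\Lambda_0$ the union of $O\cup\Delta$ and the bounded components of its complement. Then $\varphi_n=-n\Re p_n$ is adapted.

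If $\varphi_n$ is adapted to $\supp F$, then \eqref{eq:path} shows that $k(F)=\lim k_{\varphi_n}(F)$ exists and is independent of the adapted sequence. Every source vanishing near $y$ is a finite sum of such $F$. Passing to common refinements of two decompositions, we see that $k$ extends to a linear map on all sources vanishing near $y$.

\emph{Step 3: an identity.} Let $v\in\V_1$ vanish near $y$, with $\supp P_1v\subset\overline D_4\cup K\cup W_0$, and put $F_v=1_{D_4\setminus K}Lv$. We claim that
\begin{equation}\label{eq:identity}
k(F_v)=\ell(GF_v-v).
\end{equation}
Both sides are linear in $v$. Split $v$ into $(1-\chi_1)v$ and $\chi_1v$, and split the latter by a smooth partition of unity into pieces supported in discs $\Delta$ as in Step 2. We may thus assume that some sequence $\varphi_n$ is adapted to a set containing $\supp v\cap(D_7\setminus K)$. Then $\norm v_{\varphi_n}$ and $\norm{S_{\varphi_n}F_v}_{\varphi_n}$ are bounded. The function $v-S_{\varphi_n}F_v$ lies in $\Sol$, and on $W_0$ its image under $P_1$ is independent of $n$. By \eqref{eq:ell},
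\[
k_{\varphi_n}(F_v)-\ell(GF_v-v)=\ell(v-S_{\varphi_n}F_v)=O(e^{-n}).
\]
This proves \eqref{eq:identity}.

\emph{Step 4: the bound.} Let $u\in\Sol$. Take a standard cutoff $\chi\in C_c^\infty(D(y,2r))$ equal to $1$ on $D(y,r)$, and put $F=L(\chi u)=[L,\chi]u$. Then $GF=\chi u$, and $v=(1-\chi)u$ has $F_v=-F$. So \eqref{eq:identity} gives
\[
\ell(u)=k(F).
\]
Cut $F$ into four pieces $F_\theta$, $\theta\in\{\pm1,\pm i\}$, with $\Re(\theta(z-y))\ge r/2$ on $\supp F_\theta$. For $F_\theta$ use $\varphi_0=0$ and
\[
\varphi_n=\varphi\big[n\big(2\theta(z-y)/r-1\big)\big],\qquad n\ge1.
\]
By \eqref{eq:affine} this sequence is adapted to $\supp F_\theta$, with $\varphi_n(y)-\varphi_n\le2-n$ there and $\sup_{D_7}|\varphi_n|\le C(n/r)^{\kappa+1}$. We have $|k_0(F_\theta)|\le C\norm F_{2,1}$ by \eqref{eq:ell} and \eqref{eq:G}. Summing \eqref{eq:path} over consecutive weights yields
\[
|\ell(u)|\le Cr^{-\kappa-1}\norm F_{2,1}\le Cr^{-\kappa-3}\norm u_{C^1(D(y,2r))}.
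\]
By (H3) we can subtract from $u$ an element of $\Sol$ which equals the constant $u(y)$ on $D_{10}$ and is annihilated by $\ell$. This replaces the $C^1$ norm by $\sup|\p u|$.
\end{proof}

\subsection{Reduction of the order}
For $\xi\in\C^m$ and $t\ge1$ let $u_t=S_{\varphi_t}(0,\xi)\in\Sol$, where $\varphi_t=\varphi[t(z-y)]$. By Proposition \ref{prop:cgo}, \eqref{eq:affine} and \eqref{eq:ell},
\begin{equation}\label{eq:bounded}
\p u_t(y)=\xi,\qquad|\p u_t|\le C|\xi|e^{t\Re(z-y)}\ \text{ on }D_1,\qquad|\ell(u_t)|\le C|\xi|.
\end{equation}
By Lemma \ref{lem:sim}(b), the functions $\p u_t(y+\zeta/t)$ converge along subsequences to entire functions $f$ with $|f|\le C|e^\zeta|$ and $f(0)=\xi$. Liouville's theorem shows that
\begin{equation}\label{eq:blowup}
\p u_t(y+\zeta/t)\to e^\zeta\xi\quad\text{locally uniformly as }t\to\infty.
\end{equation}

\begin{lemma}\label{lem:order}
If $u\in\Sol$ and $\p u(y)=0$, then $\ell(u)=0$.
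\end{lemma}
\begin{proof}
Let $\Sol_i=\{u\in\Sol:\p u=O(|z-y|^i)\}$. By Lemma \ref{lem:sim}(a), the real linear map
\[
c_i:\Sol_i\to\C^m,\qquad c_i(u)=\lim_{z\to y}(z-y)^{-i}\p u(z),
\]
is well defined and has kernel $\Sol_{i+1}$. Let $e_i$ be a linear right inverse of $c_i$, defined on its range. By Lemma \ref{lem:local}, $\ell$ vanishes on $\Sol_i$ for $i>N$. It therefore suffices to show that if $n\ge1$ and $\ell$ vanishes on $\Sol_{n+1}$, then it vanishes on $\Sol_n$.

Expand $u_t=\sum_{i=0}^ne_i(\gamma_{i,t})+r_t$ with $r_t\in\Sol_{n+1}$. We claim that $t^{-i}\gamma_{i,t}\to\xi/i!$. Suppose that this holds for the indices $j<i$. Since the range of $c_j$ is finite dimensional, $\p e_j(\gamma_{j,t})(y+\zeta/t)\to\zeta^j\xi/j!$ for these $j$. Thus by \eqref{eq:blowup}, the function $u_t-\sum_{j<i}e_j(\gamma_{j,t})\in\Sol_i$ has a $\p$-derivative whose rescalings converge to $\sum_{j\ge i}\zeta^j\xi/j!$. Lemma \ref{lem:sim}(b) gives the claim for $i$.

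In particular $\xi$ lies in the range of $c_n$, and
\[
t^{-n}\ell(u_t)=\sum_{i=0}^nt^{i-n}\ell\big(e_i(t^{-i}\gamma_{i,t})\big)\to\ell(e_n(\xi))/n!.
\]
The left side tends to $0$ by \eqref{eq:bounded}. Since $\xi$ is arbitrary, $\ell\circ e_n=0$. Hence $\ell$ vanishes on $\Sol_n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:coeff}]
At each $y\in D_{1/2}$ the values $\p u(y)$, $u\in\Sol$, fill $\C^m$. So Lemma \ref{lem:order} gives unique matrix functions $b,b'$ on $D_{1/2}$ with
\[
\p(Tu)=b\,\p u+b'\,\overline{\p u},\qquad u\in\Sol.
\]
Near any point we can choose $2m$ elements of $\Sol$ whose $\p$-derivatives form a real basis of $\C^m$. Solving for $b,b'$ shows that they belong to $\X$. By \eqref{eq:blowup},
\[
\p(Tu_t)(y+\zeta/t)\to b(y)e^\zeta\xi+b'(y)\overline{e^\zeta\xi}.
\]
This limit is holomorphic by Lemma \ref{lem:sim}(b), applied with $\beta=|\alpha_2|$. Hence $b'=0$.

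The function $\op(b\,\p u)=\op\p(Tu)$ is real. Using $\op\p u=\Re(\alpha_1\p u)$ and the local bases, we find that almost everywhere
\[
\Im\big((\op b)w\big)=-(\Im b)\Re(\alpha_1w)\quad\text{for all }w\in\C^m.
\]
Applying this to $w$ and $iw$ gives $|\op(b-I)|\le C|\alpha_1||b-I|$. By (H2), $b=I$ on $\Sigma\cap D_{1/2}$. Lemma \ref{lem:sim}(a) shows that $b=I$ on $D_{1/2}$. So $Tu-u$ is constant on $D_{1/2}$, and it vanishes on $\Sigma$. Thus $Tu=u$. Comparing the two equations gives $\Re((\alpha_1-\alpha_2)\p u)=0$ for all $u\in\Sol$, and so $\alpha_1=\alpha_2$.
\end{proof}

\section{Poisson embedding and proofs of the main results}\label{sec:global}
\subsection{A gauge invariant Poisson embedding}
Assume the hypotheses of Theorem \ref{thm:interior}, and fix a closed conformal disc $W_0\subset W$. For $f,h\in L^{2,1}$ supported in $W_0$, put $u_j^f=G_jf$ and $v_j^h=G_j^th$. Define
\[
\Pi_j(x)=\big(u_j^f(x)\cdot v_j^h(x)\big)_{f,h},
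\]
with values in a product of copies of $\R$.

\begin{lemma}\label{lem:embed}
The map $\Pi_j$ is continuous on $M_j$, vanishes exactly on $\p M_j$, and is injective in the interior.
\end{lemma}
\begin{proof}
Interior continuity is part of Lemma \ref{lem:normal}. In a boundary chart, extend the form by reflection, and extend $u_j^f$ and $v_j^h$ as odd functions. The extensions solve equations of the same class. So they are continuous and vanish on the boundary. The remaining claims follow from Lemma \ref{lem:runge}, applied to $P_j$ and $P_j^t$.
\end{proof}

We call an interior point of $M_1$ \emph{matched} if it has a neighborhood $V$ with the following data: a conformal homeomorphism $J$ of $V$ onto an open subset of the interior of $M_2$, and an isomorphism $a:E_1|_V\to J^*E_2$ of class $\X$. We require that \eqref{eq:intertwine} holds for sections of class $\X$ with compact support in $V$, and that
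\begin{equation}\label{eq:matched}
u_2^f\circ J=a\,u_1^f,\qquad v_2^h\circ J=a^{-t}v_1^h\quad\text{on $V$, for all }f,h.
\end{equation}
Then $\Pi_2\circ J=\Pi_1$. By Lemmas \ref{lem:embed} and \ref{lem:runge}, the local pairs $(J,a)$ are unique, and they patch together on the open set of matched points. The resulting $J$ is injective. All points of $W$ are matched by the identity, since $G_1^th=G_2^th$ on $W$ by duality.

Let $\Omega$ be the component of the matched set that contains $W_0$. For $F\in L^{2,1}$ with compact support in $\Omega$, define $F_*$ by $\langle F_*,v_*\rangle=\langle F,v\rangle$.

\begin{lemma}\label{lem:green}
We have $(G_2F_*)\circ J=a\,G_1F$ on $\Omega$.
\end{lemma}
\begin{proof}
For $h$ supported in $W_0$, \eqref{eq:matched} gives
\[
\langle G_2F_*,h\rangle=\langle F_*,v_2^h\rangle=\langle F,v_1^h\rangle=\langle G_1F,h\rangle.
\]
So the claim holds on $W_0$. Both $a^{-1}(G_2F_*)\circ J$ and $G_1F$ solve $P_1u=F$ in the connected set $\Omega$. Unique continuation finishes the proof.
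\end{proof}

\begin{lemma}\label{lem:all}
The set $\Omega$ is the whole interior of $M_1$.
\end{lemma}
\begin{proof}
Suppose not. Expanding a disc inside $\Omega$, we find an interior point $x_0\in\p\Omega$ lying on the boundary of a conformal disc contained in $\Omega$. So in a suitable conformal chart centered at $x_0$, the set $\Omega$ contains $\{0<|z|<r,\ |\arg z|<\pi/3\}$ for some $r>0$.

As $x\to x_0$ in $\Omega$, every limit point $y_0\in M_2$ of $J(x)$ satisfies $\Pi_2(y_0)=\Pi_1(x_0)$. By Lemma \ref{lem:embed}, $y_0$ is unique and lies in the interior. Thus $J(x)\to y_0$. Also $y_0\notin J(\Omega)$, because $\Pi_1$ is injective. In particular neither $x_0$ nor $y_0$ lies in $W_0$.

Let $U_j=(u_j^{f_1},\dots,u_j^{f_m})$ and $V_j=(v_j^{h_1},\dots,v_j^{h_m})$, where $f_i,h_i$ are chosen so that $U_1(x_0)$ and $V_1(x_0)$ are invertible. Since $(V_2^tU_2)(y_0)=(V_1^tU_1)(x_0)$, the matrix $U_2(y_0)$ is invertible. So $U_1$ and $U_2$ are frames near $x_0$ and $y_0$. They satisfy $U_2\circ J=aU_1$ on $\Omega$, that is, $a=I$ in these frames.

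By Lemma \ref{lem:runge} there are $f,f'$ such that the first components of $U_2^{-1}u_2^f$ and $U_2^{-1}u_2^{f'}$ form a $C^1$ chart $\Xi_2$ near $y_0$. The corresponding $C^1$ map $\Xi_1$ near $x_0$ satisfies $\Xi_1=\Xi_2\circ J$ on $\Omega$. Hence $J=\Xi_2^{-1}\circ\Xi_1$ has a $C^1$ extension near $x_0$. In the same way $J^{-1}$ has a $C^1$ extension near $y_0$. So $dJ(x_0)$ is invertible, and it is conformal by continuity. Choose a conformal chart centered at $y_0$ in which $dJ(x_0)=\Id$.

Now rescale both charts by the same large factor. Then $\Sigma\subset\Omega$, the assumptions of Section \ref{sec:weights} hold, and so does (H1). By Lemma \ref{lem:green}, the map $Tu=G_2((P_1u)_*)$ satisfies (H2) and (H3). Proposition \ref{prop:conf} extends $J$ to a biholomorphism near $0$. We use this extension to change the chart at $y_0$, and rescale again. Then (H1)--(H3) hold with $J=\Id$.

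By Proposition \ref{prop:coeff} and \eqref{eq:normal}, the pair $(\Id,U_2U_1^{-1})$ satisfies \eqref{eq:intertwine} and the first identity of \eqref{eq:matched} on $D_{1/2}$. The second identity holds on $\Sigma\cap D_{1/2}$, and so on $D_{1/2}$ by unique continuation for $P_1^t$. Thus $x_0$ is matched. This contradicts $x_0\in\p\Omega$.
\end{proof}

\subsection{End of the proofs}
\begin{proof}[Proof of Theorem \ref{thm:interior}]
Apply Lemma \ref{lem:all} in both directions. The two maps are inverse to each other by Lemma \ref{lem:embed}. So $J$ is a conformal homeomorphism between the interiors, and $(J,a)$ is the identity on $W$. A conformal map between the interiors of compact bordered surfaces extends conformally to the boundaries, by Schwarz reflection. Hence $J:M_1\to M_2$ is a quasiconformal homeomorphism.

Use conformal charts in which $J=\Id$. If $U$ is a frame for $P_1$, then $aU$ is a frame for $P_2$. By \eqref{eq:intertwine} the two coefficients $Z$ in \eqref{eq:normal} are equal, and this equality is \eqref{eq:da}. In a boundary chart, \eqref{eq:da} shows that $\log(1+|a|)$ and $\log(1+|a^{-1}|)$ have gradients in $L^{2,1}$ up to the boundary. So they are bounded by (F2). Then $da\in L^2\log^2L$ by \eqref{eq:da}, and $a$ is continuous and invertible up to the boundary. By (F1), $a$ preserves $H^1$. Finally \eqref{eq:intertwine} extends to $H^1_0$ by density.

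If the bundles are complex, apply the above to the underlying real bundles and the forms $\Re\bb_j$. The map $a$ is complex linear by \eqref{eq:matched}, because $u_j^{if}=iu_j^f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If \eqref{eq:intertwine} holds, then $u\mapsto u_*$ is a bijection between solutions which preserves Cauchy data on $\Gamma$. Conversely, assume that the Cauchy data sets agree.

Choose collars of $\p M_j$, with inward coordinate $s$. On $\Gamma\times(-\infty,0]$ fix a smooth metric, the pullback of the bundle over $\Gamma$, and a smooth form of type \eqref{eq:form}. For a nonzero $\rho\in C_c^\infty(\Gamma)$ with $\rho\ge0$, attach to both surfaces the cap
\[
W^\rho=\{(x,s):\ -\rho(x)<s<0\}.
\]
This gives smooth compact surfaces $M_j^\rho$, with forms $\bb_j^\rho=\bb_j+\bb_{\rm cap}$. These forms belong to our class, since the coefficients are allowed to jump. By Appendix \ref{app:inv}, we may add to $\bb_{\rm cap}$ a potential supported in $W^\rho$ so that both Dirichlet problems have inverses $G_j$.

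Let $f\in H^{-1}$ have compact support in $W^\rho$, and let $u_1=G_1f$. Then $u_1|_{M_1}$ is a solution in $H^1_\Gamma$. Take a solution on $M_2$ with the same Cauchy data and extend it by $u_1$ on the cap. This gives $u_2\in H^1_0(M_2^\rho)$. Given a test section $v_2\in H^1_0(M_2^\rho)$, choose $v_1\in H^1_0(M_1^\rho)$ equal to $v_2$ on the cap. Equality of the Neumann data gives
\[
\bb_2^\rho(u_2,v_2)=\bb_1^\rho(u_1,v_1)=\langle f,v_2\rangle.
\]
So $u_2=G_2f$, and $G_1f=G_2f$ on $W^\rho$. Theorem \ref{thm:interior} provides $(J^\rho,a^\rho)$, equal to the identity on $W^\rho$. In particular $J^\rho$ maps $M_1$ onto $M_2$, and the pair is the identity on $\{\rho>0\}\subset\Gamma$.

Fix one such function $\rho_0$, and let $\rho\ge\rho_0$. The conformal maps $J^\rho$ and $J^{\rho_0}$ agree on $W^{\rho_0}$, and hence on $M_1^{\rho_0}$. The difference $a^\rho-a^{\rho_0}$ solves the linear equation \eqref{eq:da} and vanishes on $W^{\rho_0}$. It is zero by Lemma \ref{lem:sim}(a). Thus the restriction $(J,a)$ to $M_1$ is independent of $\rho$, and it is the identity on all of $\Gamma$. Given $u,v\in H^1_\Gamma$, choose $\rho$ positive on the supports of their traces, and extend them to $H^1_0(M_1^\rho)$. Subtracting the equal contributions of the cap gives \eqref{eq:intertwine}.

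Equation \eqref{eq:da} follows from \eqref{eq:intertwine} as in the previous proof.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:schr} and \ref{cor:conn}]
If $\nabla^j=d+\omega_j$ locally, then $B_j=\omega_j$ and $A_j=-\omega_j$. So \eqref{eq:da} reads $da=a\omega_1-(J^*\omega_2)a$, which says that $a$ intertwines the connections. The connection terms in \eqref{eq:intertwine} therefore agree. What remains is $Q_1\,dV_{g_1}=a^{-1}J^*(Q_2\,dV_{g_2})a$. This proves Corollary \ref{cor:conn}. For Schr\"odinger operators $\omega_j=0$, so $a$ is constant and equal to $1$.

For smooth metrics the conformal charts are smooth up to the boundary, and hence so are $J$ and $J^{-1}$. In the last case of Corollary \ref{cor:schr}, the principal symbols of the DN maps show that $g_1$ and $g_2$ induce the same metric on $\Gamma$. Thus the Neumann data $Nu=\p_\nu u\,dS$ agree, first for smooth Dirichlet data and then for all by density. Restricting $g_1=\lambda J^*g_2$ to $T\Gamma$ gives $\lambda|_\Gamma=1$.
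\end{proof}

\appendix
\section{Auxiliary results}
\subsection{Quasiconformal invariance}\label{app:qc}
Let $f$ be quasiconformal and put $s=|\det Df|\circ f^{-1}$. By Bojarski's higher integrability theorem \cite{AIM}, $\int s^\eps=\int|\det Df|^{1+\eps}$ is locally finite for some $\eps>0$. One-forms and densities transform with
\[
|f^*A|^2\le C|A\circ f|^2|\det Df|,\qquad f^*Q=(Q\circ f)|\det Df|.
\]
For $k=1,2$ we have
\[
t\log^k(e+ts)\le C\big(t\log^k(e+t)+s^\eps+1\big),
\]
as one sees by distinguishing whether $s\le(e+t)^{2/\eps}$ or not. Changing variables and taking $t=|A|^2$ or $t=|Q|$ shows that \eqref{eq:class} is preserved. Bojarski's theorem also shows that the transition functions of $E$ have gradients in $L^p$, for some $p>2$, in conformal charts. So sections of class $\X$ are well defined.

\subsection{Proof of Lemma \ref{lem:normal}}\label{app:normal}
(a) Fix a disc $D$ centered at the given point. Let $P_r$ be the operator on $D$ obtained by setting $A,B,Q$ equal to zero outside the concentric disc of radius $r$. Put $\X_0=\{u\in H^1_0(D):\nabla u\in L^{2,1}(D)\}$. By (F2) and interpolation of the $L^p$ estimates, the inverse of the Dirichlet Laplacian maps $L\log L+\operatorname{div}L^{2,1}$ into $\X_0$. By (F1), for small $r$ the equation $P_ru=F$ is solved by a Neumann series. This series converges in $H^1_0(D)$ for $F\in H^{-1}$, and in $\X_0$ for $F\in L\log L+\operatorname{div}L^{2,1}$.

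For a cutoff $\chi$ supported in the small disc,
\[
P_r(\chi u)=\chi Pu-\operatorname{div}(u\nabla\chi)-\nabla\chi\cdot(\nabla u+Bu)+(A\cdot\nabla\chi)u\in L^2.
\]
So $\chi u\in\X_0$, with the corresponding estimate. The matrix $U=I-P_r^{-1}(P_rI)$ tends to $I$ uniformly as $r\to0$, so it is a frame near the point.

(b) Test the equation for the $i$th column of $U$ with $u_i\tilde v$, where $\tilde v=U^{-t}v$, and sum over $i$. Subtracting the result from $\bb(Uu,\tilde v)$ leaves
\[
\int(U\nabla u)\cdot\nabla\tilde v+\big((AU-BU-\nabla U)\cdot\nabla u\big)\cdot\tilde v.
\]
Since $U^t\nabla\tilde v=\nabla v-(\nabla U)^t\tilde v$, this equals \eqref{eq:normal}. For real $u$ we have $Z\cdot\nabla u=4\Re(\alpha\,\p u)$.

(c) Let $\chi$ be a cutoff supported in a disc on which $\norm\alpha_{2,1}$ is small, and let $w=\chi\,\p u$. On this disc
\[
w=\op^{-1}\Re(\alpha w)+\op^{-1}(\chi Lu+\p u\,\op\chi).
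\]
The last term is continuous. By (F1) and (F2), $w\mapsto\op^{-1}\Re(\alpha w)$ is a contraction both on $L^{2,\infty}$ and on $C^0$. So $w$ is continuous, with the stated bound. Then $\op w\in L^{2,1}$, and $\nabla w\in L^{2,1}$ by (F2). \qed

\subsection{Removing Dirichlet eigenvalues}\label{app:inv}
By (F1) and approximation by bounded coefficients, the lower order terms of $P:H^1_0\to H^{-1}$ are compact. So $P$ is Fredholm of index zero. Suppose that it is not invertible, and take nonzero $u\in\ker P$ and $v\in\ker P^t$. By unique continuation both are nonzero at some point of any given open set $W$. Choose a smooth potential $Q_0$ with compact support in $W$ such that $\int Q_0u\cdot v\ne0$.

The Lyapunov--Schmidt reduction of $P+tQ_0$ to $\ker P\times\ker P^t$ is the matrix $t\big(\int Q_0u_i\cdot v_k\big)+O(t^2)$. It is nonzero for small $t\ne0$, so the dimension of the kernel drops. Iterating, we see that the potentials in $C_c^\infty(W)$ which make $P$ invertible are dense in the supremum norm. They also form an open set. Hence one potential works for two given operators at once.

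\begin{thebibliography}{99}
\bibitem{AGTU} P. Albin, C. Guillarmou, L. Tzou and G. Uhlmann, Inverse boundary problems for systems in two dimensions, \emph{Ann. Henri Poincar\'e} 14 (2013), 1551--1571.
\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin, \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}, Princeton University Press, 2009.
\bibitem{ALP} K. Astala, M. Lassas and L. P\"aiv\"arinta, Calder\'on's inverse problem for anisotropic conductivity in the plane, \emph{Comm. Partial Differential Equations} 30 (2005), 207--224.
\bibitem{AP} K. Astala and L. P\"aiv\"arinta, Calder\'on's inverse conductivity problem in the plane, \emph{Ann. of Math.} 163 (2006), 265--299.
\bibitem{BS} C. Bennett and R. Sharpley, \emph{Interpolation of Operators}, Academic Press, 1988.
\bibitem{BTW} E. Bl\aa sten, L. Tzou and J.-N. Wang, Uniqueness for the inverse boundary value problem with singular potentials in 2D, \emph{Math. Z.} 295 (2020), 1521--1535.
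\bibitem{BU} R. Brown and G. Uhlmann, Uniqueness in the inverse conductivity problem for nonsmooth conductivities in two dimensions, \emph{Comm. Partial Differential Equations} 22 (1997), 1009--1027.
\bibitem{Bu} A. L. Bukhgeim, Recovering a potential from Cauchy data in the two-dimensional case, \emph{J. Inverse Ill-Posed Probl.} 16 (2008), 19--33.
\bibitem{CLLT} C. I. C\^arstea, T. Liimatainen, Y.-H. Lin and W. Trad, The conformal Poisson embedding method for the anisotropic Calder\'on problem with a potential, arXiv:2610.13592.
\bibitem{CLT} C. I. C\^arstea, T. Liimatainen and L. Tzou, The Calder\'on problem on Riemannian surfaces and of minimal surfaces, arXiv:2406.16944.
\bibitem{CW} C. I. C\^arstea and J.-N. Wang, Uniqueness for the inverse Schr\"odinger problem in the plane with $L^p$ potentials, $p>1$, arXiv:2609.28046.
\bibitem{DKN} T. Daud\'e, N. Kamran and F. Nicoleau, Non-uniqueness results for the anisotropic Calder\'on problem with data measured on disjoint sets, \emph{Ann. Inst. Fourier} 69 (2019), 119--170.
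\bibitem{Fe} A. Feizmohammadi, The planar Calder\'on problem for $L^p$ potentials, arXiv:2609.28047.
\bibitem{GT1} C. Guillarmou and L. Tzou, Calder\'on inverse problem with partial data on Riemann surfaces, \emph{Duke Math. J.} 158 (2011), 83--120.
\bibitem{GT2} C. Guillarmou and L. Tzou, Identification of a connection from Cauchy data on a Riemann surface with boundary, \emph{Geom. Funct. Anal.} 21 (2011), 393--418.
\bibitem{IUY1} O. Imanuvilov, G. Uhlmann and M. Yamamoto, The Calder\'on problem with partial data in two dimensions, \emph{J. Amer. Math. Soc.} 23 (2010), 655--691.
\bibitem{IUY2} O. Imanuvilov, G. Uhlmann and M. Yamamoto, Partial Cauchy data for general second order elliptic operators in two dimensions, \emph{Publ. Res. Inst. Math. Sci.} 48 (2012), 971--1055.
\bibitem{IY1} O. Imanuvilov and M. Yamamoto, Inverse boundary value problem for Schr\"odinger equation in two dimensions, \emph{SIAM J. Math. Anal.} 44 (2012), 1333--1339.
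\bibitem{IY2} O. Imanuvilov and M. Yamamoto, Inverse problem by Cauchy data on an arbitrary sub-boundary for systems of elliptic equations, \emph{Inverse Problems} 28 (2012), 095015.
\bibitem{LLS} M. Lassas, T. Liimatainen and M. Salo, The Poisson embedding approach to the Calder\'on problem, \emph{Math. Ann.} 377 (2020), 19--67.
\bibitem{LU} M. Lassas and G. Uhlmann, On determining a Riemannian manifold from the Dirichlet-to-Neumann map, \emph{Ann. Sci. \'Ecole Norm. Sup.} 34 (2001), 771--787.
\bibitem{Ma} Y. Ma, The Calder\'on problem in the $L^p$ framework on Riemann surfaces, arXiv:2007.06523.
\bibitem{Na} A. Nachman, Global uniqueness for a two-dimensional inverse boundary value problem, \emph{Ann. of Math.} 143 (1996), 71--96.
\bibitem{OA1} OpenAI, Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch, preprint, September 2026, github.com/openai/math.
\bibitem{OA2} OpenAI, Determination of a metric and a unitary connection from one boundary patch, preprint, October 2026, github.com/openai/math.
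\bibitem{St} E. M. Stein, Editor's note: the differentiability of functions in $\R^n$, \emph{Ann. of Math.} 113 (1981), 383--385.
\bibitem{Tr} N. Trudinger, On imbeddings into Orlicz spaces and some applications, \emph{J. Math. Mech.} 17 (1967), 473--483.
\bibitem{Tz} L. Tzou, The reflection principle and Calder\'on problems with partial data, arXiv:1602.03274.
\end{thebibliography}

\end{document}
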